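# S-duality for the quantum cohomology of Hitchin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected group, and let $M$ be the moduli stack of anisotropic $G$-Higgs bundles on a curve of genus at least two. We prove that:

1. equivariant quantum multiplication by the theta divisor of $M$ is the twisted elliptic Calogero–Moser Hamiltonian, acting through Hecke operators;
2. the quantum connection is modular in the Kähler parameter $\tau$;
3. on the stable part of the cohomology, the substitution $\tau\mapsto-1/n\tau$, where $n$ is the lacing number, carries this connection to that of the Langlands dual root system.

## 1 Introduction

### 1.1 Motivations

**1.1.1.** Bu, Davison, Ibáñez Núñez, Kinjo and Pădurariu [BDIKP, §10.3] use BPS cohomology to formulate topological mirror symmetry for Higgs bundles with arbitrary reductive structure group. Their conjecture compares two graded vector spaces. It is a shadow of S-duality, which compares two *families* of theories depending on a coupling $\tau$ in the upper half plane. This paper concerns the dependence on $\tau$.

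**1.1.2. Historical background.** S-duality predicts that $\mathcal N=4$ Yang–Mills theory with group $G$ and coupling $\tau$ is equivalent to the theory with group $G^\vee$ and coupling $-1/n\tau$; see [KW]. After reduction on a curve, the theory becomes a sigma model on the Hitchin moduli space, and $\tau$ becomes its Kähler parameter [BJSV, HMS].

The best known cohomological consequences do not involve $\tau$. They include the Hausel–Thaddeus conjecture [HT], proved in [GWZ, MS], and Ngô's comparison of stable cohomology for dual root systems [Ngô]. In algebraic geometry, the Kähler parameter enters through the quantum connection. This leads to the following question.

**Question 1.1.3.** Is the quantum connection of a Hitchin system modular? Does its expansion at $\tau=0$ count curves in the dual Hitchin system?

We give a positive answer in every Lie type and every genus $g\ge2$, over the anisotropic locus.

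### 1.2 Main results

**1.2.1. The quantum connection.** Let $C$ be a smooth projective complex curve of genus $g\geq2$. Let $G$ be simple and simply connected of rank $r$, with roots $\Phi$, coroot lattice $Q^\vee\subset\mathfrak t$ and Weyl group $W$. Normalize the invariant form so that
$$\ell_\alpha:=\tfrac12(\alpha^\vee,\alpha^\vee)$$
has minimum $1$. Its maximum is the lacing number $n\in\{1,2,3\}$.

Let $\chi\colon M\to A$ be the Hitchin fibration over the anisotropic locus (§2.1). The group $\mathbb G_m$ scales the Higgs field, with equivariant parameter $\hbar$. The space $H=\mathrm H^*_{\mathbb G_m}(M)$ is finite-dimensional, since the action has finite stabilizers.

The invariant form defines a class $\Omega\in \mathrm H^4(\mathrm BG)$, and $\Theta=-\frac12\int_C\Omega$ is the theta divisor. Let $\overline M_d$ be the stack of two-pointed genus zero stable maps to $M$ of $\Theta$-degree $d$. With $q=\exp(2\pi i\tau)$, set
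$$\Theta\star\gamma=\Theta\gamma+\sum_{d>0}d\,q^d\,\mathrm{ev}_{2*}\bigl(\mathrm{ev}_1^*\gamma\cap[\overline M_d]^{\rm vir}\bigr).$$
For $z\in\mathbb C^\times$, the normalized quantum connection is
$$\nabla=q\frac{d}{dq}-\frac1z\,(\Theta\star{}+c_G\hbar),\qquad c_G=\frac{g-1}{6}\sum_{\alpha>0}\ell_\alpha .$$
The constant $c_G$ only changes the equivariant lift of $\Theta$.

**1.2.2. Hecke operators.** Put $K=c_1(\omega_C)$ and $u=K+\hbar$. Let $R=\mathbb C[Q^\vee]^W$ be the ring of invariant functions on the dual torus $T^\vee$, and write $X^\lambda$ for monomials. Modifying a Higgs bundle at a moving point of $C$ defines an action of $R$ on $H\otimes \mathrm H^*(C)$. For an operator $b$ on this space, define $\mathrm{Tr}(b)\in\mathrm{End}(H)$ by
$$\mathrm{Tr}(b)\gamma=\int_C b(\gamma\otimes1).$$

The Weierstrass function of the lattice $2\pi i(\mathbb Z+\tau\mathbb Z)$ satisfies
$$\wp(\alpha^\vee;\tau)=\frac1{12}+\frac{X^{\alpha^\vee}}{(1-X^{\alpha^\vee})^2}+\sum_{k\ge1}\frac{kq^k}{1-q^k}\bigl(X^{k\alpha^\vee}+X^{-k\alpha^\vee}-2\bigr).\tag{1}$$

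**Theorem 1.2.3.** *On $H$ we have*
$$\Theta\star{}=\Theta+\hbar\,\mathrm{Tr}\Bigl(u\sum_{\alpha>0}\ell_\alpha\bigl(\wp(\alpha^\vee;\ell_\alpha\tau)-\wp(\alpha^\vee;i\infty)\bigr)\Bigr).$$

We will see that cup product with $\Theta$ is the trace of the trigonometric Calogero–Moser Hamiltonian. Hence $\Theta\star{}+c_G\hbar$ is the trace of the twisted elliptic Hamiltonian
$$-\tfrac12K^2\Delta+u(u-K)\sum_{\alpha>0}\ell_\alpha\,\wp(\alpha^\vee;\ell_\alpha\tau).$$

Let $H_{\rm st}\subset H$ be Ngô's stable part, recalled in §3.2.3.

**Theorem 1.2.4 (Modularity).** *There are a representation $\rho$ of $\mathrm{SL}_2(\mathbb C)$ on $H$, with generators $e,h,f$, and an integer $N$, such that $\Theta\star{}$ converges for $|q|<1$ to a finite sum*
$$\Theta\star{}+c_G\hbar=e+\sum_{j\ge0}\Psi_j(\tau),\qquad[h,\Psi_j]=-j\Psi_j,\quad[f,\Psi_j]=0 .$$
*Here $\Psi_j$ is an $\mathrm{End}(H)$-valued modular form of weight $j+2$ for $\Gamma(N)$. All these operators preserve $H_{\rm st}$, and on $H_{\rm st}$ the $\Psi_j$ are modular for $\Gamma_0(n)$.*

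*For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb R)$, put*
$$J(\gamma,\tau)=\rho\begin{pmatrix}c\tau+d&0\\ zc/2\pi i&(c\tau+d)^{-1}\end{pmatrix}.$$
*If $s$ is $\nabla$-flat, then so is $J(\gamma,\tau)s(\gamma\tau)$ for $\gamma\in\Gamma(N)$. If $s$ takes values in $H_{\rm st}$, this holds for all $\gamma\in\Gamma_0(n)$.*

Let $G'$ be the universal cover of $G^\vee$, and mark the objects attached to it by a prime. Let $w_n=\left(\begin{smallmatrix}0&-1/\sqrt n\\ \sqrt n&0\end{smallmatrix}\right)$.

**Theorem 1.2.5 (S-duality).** *There is an $\mathrm{SL}_2$-equivariant isomorphism $\mathcal S\colon H_{\rm st}\to H'_{\rm st}$, independent of $\tau$ and $z$, such that*
$$s(\tau)\longmapsto \mathcal S\,J(w_n,\tau)\,s(-1/n\tau)$$
*is a bijection from the flat sections of $\nabla$ on $H_{\rm st}$ to those of $\nabla'$ on $H'_{\rm st}$.*

**1.2.6. Scope.** Over $A$ the stack $M$ is smooth and Deligne–Mumford, so its BPS cohomology is its ordinary cohomology, up to a shift. Theorem 1.2.5 thus refines one summand of topological mirror symmetry, the one with trivial loop and trivial endoscopic character. We do not treat twisted sectors or the complement of $A$. In particular, we do not prove the conjecture of [BDIKP] itself.

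**1.2.7. Relation to other works.** Nesterov [Nes] proposed an enumerative S-duality for genus one invariants in type A. Oberdieck [Ob, Question 1.4] asked whether the fibre class invariants of Lagrangian fibrations are always quasi-Jacobi forms. The quantum cohomology of Hitchin systems is also the subject of a recent preprint of Jiang and Tseng [JT], with which we have not made a detailed comparison.

The twisted elliptic Hamiltonian and its Langlands symmetry are known from mass-deformed $\mathcal N=4$ theory [DW, DP]. The connection in Theorem 1.2.4 has the shape of the elliptic KZB connection [CEE].

The proof builds on several earlier ideas:

- The Cherednik algebra action, and the method of checking identities between correspondences on an open set, are due to Yun [Y1].
- The reduction of quantum multiplication to top-dimensional cycles is due to Braverman, Maulik and Okounkov [BMO].
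- An $\mathfrak{sl}_2$-triple was built from Hecke operators for $\mathrm{GL}_r$ in [HMMS].
- The isogeny of §5.2 is Ngô's. Yun [Y2] established a related duality for Hecke operators and Chern classes on perverse cohomology.

**Notations and conventions.** Cohomology has complex coefficients. Homology means Borel–Moore homology, indexed by complex dimension. On an ind-stack, classes are supported on closed substacks of finite type.

## 2 The anisotropic Hitchin fibration

In this section we prove the dimension estimates on which the paper relies. We allow poles, which will be needed in §4.

### 2.1 Recollections

Let $L=\omega_C(D)$, where $D\geq0$ is reduced. A point $a\in \mathrm H^0(C,(\mathfrak t\otimes L)/W)$ has a cameral curve $C_a\subset\mathfrak t\otimes L$ and a discriminant $\mathfrak d_a\subset C$. It is *anisotropic* if $C_a\to C$ is generically étale and its monodromy fixes no non-zero vector of $\mathfrak t$.

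Let $\chi\colon M_L\to A_L$ be the Hitchin fibration over this open locus. We omit $L$ when $D=0$. Write $\widetilde C$ for the universal cameral curve, and call a point *unramified* if it lies off $\mathfrak d$. We use the following facts from [Fal] and [Ngô, §§2–4, 6]; see also [dCFFM] for $D=0$.

1. The stack $M_L$ is smooth, connected and Deligne–Mumford, and $M$ is symplectic. The map $\chi$ is proper and flat, and $\Theta$ is relatively ample.
2. Since $G$ is simply connected, the regular centralizer $J_a$ is the sheaf of $W$-equivariant maps $C_a\to T$. The smooth group stack $P\to A_L$ of $J$-torsors acts on $M_L$. The everywhere regular Higgs bundles form a $P$-torsor, which is dense in each fibre.
3. An unramified point $\tilde x\in C_a$ defines a homomorphism $Q^\vee\to P_a$, written $\lambda\mapsto p_\lambda(\tilde x)$, by modification at $\tilde x$. It surjects onto the finite group $\pi_0(P_a)$.
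4. The affine Springer fibre of $m\in\chi^{-1}(a)$ at $x\in C$ has dimension $\delta_x=\frac12(\mathrm{mult}_x\mathfrak d_a-c_x)$. Here $c_x$ is the codimension in $\mathfrak t$ of the invariants of the local monodromy [KL, Bez].

Put $\delta(a)=\sum_x\delta_x$.

### 2.2 The $\delta$-strata

Call $a$ *nodal* if, at each $x\in\mathfrak d_a$, exactly one pair of roots $\pm\alpha$ vanishes on a given branch $\varphi$ of $C_a$, and $\alpha(\varphi)^2$ has order $1$ or $2$. The points of order $2$ are the *nodes*, and there are $\delta(a)$ of them. Near a node, $\alpha(\varphi)^2$ deforms as a unit times $(t-t_0)^2-b$. We call the function $b$ on $A_L$ the *smoothing parameter* of the node.

**Lemma 2.2.1.** *Let $S\subset A_L$ be irreducible, and let $\delta$ be the generic value of $\delta(a)$ on $S$. Then $\operatorname{codim}S\ge\delta$. If equality holds and $\deg D\ge2$, then a general $a\in S$ is nodal, and its smoothing parameters have independent differentials.*

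*Proof.* We adapt the classical deformation argument for Severi varieties. Take $a\in S$ general, and let $\pi\colon C'\to C$ be the normalized cameral cover. Set
$$\mathcal N=\pi_*\bigl(\mathfrak t\otimes\pi^*L\otimes\omega_{C'/C}\bigr)^W .$$
Its Serre dual is $\pi_*(\mathfrak t^*\otimes\mathcal O_{C'})^W(-D)$. Hence $\mathrm H^1(\mathcal N)=0$ by anisotropy. If $\deg D\geq 2$, then also $\mathrm H^1(\mathcal N(-x))=0$ for all $x$, so $\mathcal N$ is globally generated. Since $\deg\mathcal N=r\deg L+\frac12\sum c_x$, Riemann–Roch gives $h^0(\mathcal N)=\dim A_L-\delta$.

As $s\in S$ varies near $a$, each point $x(s)$ of the discriminant moves holomorphically. Let $t$ be a coordinate there, let $k$ be the order of the local monodromy, and put $\sigma^k=t-x(s)$. A branch $\varphi(s,\sigma)$ of the cameral curve is then holomorphic. Its derivative along a tangent vector of $S$, with $t$ fixed, is
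$$\dot\varphi=\partial_s\varphi-\dot x\,\partial_t\varphi,\qquad\partial_t=(k\sigma^{k-1})^{-1}\partial_\sigma .$$
This has a pole of order at most $k-1$. We obtain an injection $\mathrm T_aS\to \mathrm H^0(\mathcal N)$, which proves the inequality.

Suppose that equality holds and $\deg D\geq2$. Then the sections $\dot\varphi$ span the fibre $\mathcal N|_x$, of dimension $r$. Let $\mathfrak z\subsetneq\mathfrak t$ be the common kernel of the roots vanishing on $\varphi(s,0)$. The image of $\dot\varphi$ in $\mathcal N|_x$ lies in $\mathfrak z+\mathbb C\,\partial_t\varphi$. Therefore $\mathfrak z=\ker\alpha$ for some root $\alpha$, and the class of $\partial_t\varphi$ is not in $\mathfrak z$. This means that $k\le2$ and that $\alpha(\varphi)$ has order one in $\sigma$. So $a$ is nodal.

Finally, consider a tangent vector of $A_L$ killed by the differentials of all the smoothing parameters. Its $\dot\varphi$ is regular at the nodes, so it lies in $\mathrm H^0(\mathcal N)$. Such vectors therefore form a subspace of codimension at least $\delta$. ∎

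### 2.3 Hecke stacks

**2.3.1.** For a family of divisors $\mathfrak e$ on $C$, let $\mathcal H(\mathfrak e)$ classify pairs $m,m'\in M_L$ together with an isomorphism off $\mathfrak e$. It is ind-proper over either factor, and its fibres are products of affine Springer fibres. Lemma 2.2.1 gives
$$\dim\mathcal H(\mathfrak d)\le\dim M_L.\tag{2}$$

Let $\mathcal H_1\to A_L\times C$ and $\mathcal H_2\to A_L\times C^2$ be the Hecke stacks for one and two moving points. By (2), a class of dimension $\dim M_L+1$ on $\mathcal H_1$ is determined by its restriction to the unramified locus.

Let $Z_\lambda\subset\mathcal H_1\times_{A_L\times C}\widetilde C$ be the closure of the locus of triples $(m,p_\lambda(\tilde x)m,\tilde x)$. For $F=\sum F_\lambda X^\lambda\in R$, let $[F]$ be the pushforward to $\mathcal H_1$ of $|W|^{-1}\sum F_\lambda[Z_\lambda]$.

**Lemma 2.3.2.** *Let $\nu\colon\Sigma\to M_L$ be a family of genus zero stable maps, whose first marking has image $m$. Off the discriminant, there is a unique isomorphism of families of Higgs bundles $\nu\cong m$ which is the identity at the marking.*

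*Proof.* The map $\chi\circ\nu$ is constant on each curve. Off the discriminant, the isomorphisms from $m$ to $\nu$ form a torsor under the torus $J$. Its degree on a component of $\Sigma$ is a monodromy-invariant cocharacter, and hence is zero. A torus torsor of multidegree zero on a family of genus zero curves is pulled back from the base. The marking trivializes it. ∎

Thus $(\mathrm{ev}_1,\mathrm{ev}_2)$ lifts to a map $\mathrm{ev}\colon\overline M_d\to\mathcal H(\mathfrak d)$. The same proof applies to twisted curves with at most one stacky marking, and shows that they have no stacky points at all. Hence §1.2.1 agrees with orbifold quantum multiplication on the untwisted sector.

## 3 Hecke operators

In this section we construct the $\mathfrak{sl}_2$-triple and express $\Theta$ in terms of it. We take $D=0$.

### 3.1 The Cherednik algebra

**3.1.1.** Let $\widetilde M\to M\times C$ classify Borel reductions at $x$ that are compatible with the Higgs field. For a weight $\xi$, we also write $\xi$ for the first Chern class of the line bundle on $\widetilde M$ attached to $-\xi$.

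Let $\theta$ be the highest root, and put $\alpha_0=-K-\theta$. We regard $\mathfrak t^*\oplus\mathbb CK\oplus\mathbb C\Theta$ as the affine weight space, with $\langle K,\alpha_i^\vee\rangle=0$ and $\langle\Theta,\alpha_i^\vee\rangle=\delta_{i0}$.

**Proposition 3.1.2 (Yun).** *The group $Q^\vee\rtimes W$ acts on $\mathrm H^*_{\mathbb G_m}(\widetilde M)$, fixing $1$ and commuting with $\mathrm H^*(C)[\hbar]$. For every affine weight $\xi$ and $0\le i\le r$,*
$$s_i\,\xi-\bigl(\xi-\langle\xi,\alpha_i^\vee\rangle\alpha_i\bigr)s_i=\langle\xi,\alpha_i^\vee\rangle\,u.\tag{3}$$
*The $W$-invariants are $H\otimes \mathrm H^*(C)$, and $F\in R$ acts on them by the correspondence $[F]$.*

*Proof.* This is proved in [Y1] without $\mathbb G_m$, and for twists of degree at least $2g$. We recall the construction, which needs neither restriction.

For each proper subset of the affine simple roots, $\widetilde M$ maps to the corresponding stack of parahoric Higgs bundles. This map is a base change of the Grothendieck–Springer map of the Levi quotient, with the Lie algebra twisted by a line of class $u$. By proper base change, the finite Springer actions pull back. They are compatible, so they give all the Coxeter relations, as in [Lus]. They also give the description of the $W$-invariants.

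The $i$-th $\mathbb P^1$-fibration of the stack of parabolic bundles has relative tangent class $\alpha_i$; for $i=0$ the tangent line is $t^{-1}\mathfrak g_\theta$. The class $\xi$ has degree $\langle\xi,\alpha_i^\vee\rangle$ on its fibres (see [KNR] for $\Theta$). So $\xi-\frac12\langle\xi,\alpha_i^\vee\rangle\alpha_i$ comes from the base, and it suffices to prove (3) for $\xi=\alpha_i$.

This can be checked on the universal rank one Grothendieck–Springer map $\pi$, whose convolution algebra acts faithfully on $\mathbb C[\alpha_i,u]$. There $1+s_i=\pi^*\pi_*$ and $\pi_*=\int_{\mathbb P^1}(\alpha_i+u)\cdot(-)$. Hence $s_i(1)=1$ and $s_i(\alpha_i)=2u-\alpha_i$, which gives (3).

The action of $F$ is built from cohomological correspondences supported on modifications at $x$. Since $M\times C$ is smooth, it is given by a class of dimension $\dim M+1$ on $\mathcal H_1$. On the unramified locus $X^\lambda$ is translation by $p_\lambda$, which fixes our sign convention for $p_\lambda$. So this class is $[F]$, by §2.3.1. ∎

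**3.1.3. The Calogero–Moser form.** Let $\mathbf H$ be the algebra over $\mathbb C[K,u]$ generated by $Q^\vee\rtimes W$ and $\mathrm{Sym}\,\mathfrak t^*$, subject to (3). Here $K$ and $u$ are formal central variables. This is the trigonometric Cherednik algebra. Its spherical subalgebra $\mathbf B$ contains $R$ and $\Omega$, and acts on $H\otimes \mathrm H^*(C)$.

Cherednik's faithful polynomial representation sends $\xi\in\mathfrak t^*$ to
$$-K\partial_\xi-u\sum_{\alpha>0}\frac{\xi(\alpha^\vee)}{1-X^{-\alpha^\vee}}(1-s_\alpha)+\frac u2\sum_{\alpha>0}\xi(\alpha^\vee).\tag{4}$$
Restrict to $W$-invariant functions, and conjugate by the $(u/K)$-th power of the Weyl denominator. This embeds $\mathbf B$ into differential operators on the regular part of $T^\vee$, with coefficients in $\mathbb C[K^{\pm1},u]$. In this realization (see [Op]), $R$ acts by multiplication, and
$$\Omega=K^2\Delta-2u(u-K)V,\qquad V=\sum_{\alpha>0}\frac{\ell_\alpha X^{\alpha^\vee}}{(1-X^{\alpha^\vee})^2}.\tag{5}$$

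The polynomial $\Omega-2K\Theta$ is invariant under all the affine reflections, so it commutes with $\mathbf H$ by (3). Thus $\mathrm{ad}\,\Theta$ is the derivation of $\mathbf B$ given by
$$[\Theta,b]=(2K)^{-1}[\Omega,b].\tag{6}$$
The division takes place in the abstract algebra $\mathbf B$, which has no $K$-torsion.

### 3.2 Traces

By definition, $\mathrm{Tr}(\Omega)=-2\Theta$ and $[\Theta,\mathrm{Tr}(b)]=\mathrm{Tr}([\Theta,b])$.

**Proposition 3.2.1.** *Let $F,F'\in R$ and $c,c'\in \mathrm H^{\rm even}(C)[\hbar]$. The operators $F$ and $F'$, taken at two independent points of $C$, commute. Moreover,*
$$\bigl[[\Theta,\mathrm{Tr}(cF)],\mathrm{Tr}(c'F')\bigr]=-\mathrm{Tr}\bigl(cc'\,(dF,dF')\bigr),\tag{7}$$
*where $(dX^\lambda,dX^\mu)=(\lambda,\mu)X^{\lambda+\mu}$.*

*Proof.* We compute on $\mathcal H_2$, before integrating over the two points $x$ and $y$. All the classes involved have dimension greater than $\dim M$. By (2), we may therefore delete the locus $x=y\in\mathfrak d$.

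On what remains, $\delta_x+\delta_y\le\delta(a)$. So the stack of two successive modifications has dimension at most $\dim M+1$ over the locus where $x$ or $y$ is ramified. Hence the composite of $[Z_\lambda]$ and $[Z_\mu]$, in either order, is the closure of its unramified part. Both composites are then pushforwards of the closure $Z$ of the locus of commuting squares
$$m,\quad m_x=p_\lambda(\tilde x)m,\quad m_y=p_\mu(\tilde y)m,\quad m_{xy}=p_\lambda(\tilde x)p_\mu(\tilde y)m .$$
This proves commutativity. It also shows that the double commutator is the pushforward of
$$\bigl(\Theta(m_{xy})-\Theta(m_x)-\Theta(m_y)+\Theta(m)\bigr)\cap[Z].$$

The determinant of the cohomology of the adjoint bundle has class $-2h^\vee\Theta$, where $h^\vee$ is the dual Coxeter number. Its alternating product over the square is canonically trivial where $x\ne y$.

Near $x=y$ both points are unramified, and the adjoint bundle splits into its Cartan part and root lines. For a line bundle twisted by $kx+ly$, the trivialization has order $kl$ along $x=y$. So along $\tilde x=\tilde y$ our trivialization has order
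$$\sum_{\alpha\in\Phi}\alpha(\lambda)\alpha(\mu)=2h^\vee(\lambda,\mu).$$
This component contributes $-(\lambda,\mu)[Z_{\lambda+\mu}]$. The other components over $x=y$ contribute the same expression with $\mu$ replaced by $w\mu$, for $w\in W$. Summing over $\lambda$ and $\mu$ gives (7). ∎

**Lemma 3.2.2.** *The $R$-module $H\otimes \mathrm H^*(C)$ is supported on finitely many torsion points of $T^\vee/W$.*

*Proof.* The class $[F]$ defines an endomorphism of $\mathrm R\chi_*\mathbb C\boxtimes\mathbb C_C$. On each cohomology sheaf it is constant along $C$, so we may compute it at an unramified point. There it acts on $\mathrm H^*(\chi^{-1}(a))$ as $\sum F_\lambda\, p_\lambda(\tilde x)$.

Translations act through the groups $\pi_0(P_a)$, whose orders divide a fixed integer $N_0$. So the ideal of $T^\vee[N_0]$ in $R$ kills every cohomology sheaf, and a power of it kills the complex. ∎

**3.2.3. Completion and the stable part.** Let $\widehat R$ be the completion of $R$ along these points. Near each such $\kappa\in T^\vee$ we use the coordinate $\eta\in\mathfrak t^*$ given by $\kappa\exp(\eta)$.

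The algebra $\mathbf B$ consists of differential operators. So its product, its action on $H\otimes\mathrm H^*(C)$ and the derivation (6) extend by continuity to $\widehat R\otimes_R\mathbf B$. The realization (5) remains faithful, by flatness. Formula (7) likewise extends to $\widehat R$.

Let $\varepsilon\in\widehat R$ be the idempotent supported at $\kappa=1$, and put $\pi_{\rm st}=\mathrm{Tr}([\mathrm{pt}]\,\varepsilon)$. The proof of Lemma 3.2.2 shows that $\pi_{\rm st}$ cuts out the summand of $\mathrm R\chi_*\mathbb C$ on which $\pi_0(P)$ acts trivially. This is Ngô's *stable part*, and we set $H_{\rm st}=\pi_{\rm st}H$.

The idempotents $\varepsilon$ and $\pi_{\rm st}\otimes1$ commute and have nilpotent difference, so they are equal. Hence the action of $\mathrm{Tr}(cF)$ on $H_{\rm st}$ depends only on the germ of $F$ at $1$.

### 3.3 The $\mathfrak{sl}_2$-triple

Define $F_2,V^0\in\widehat R$ by their germs at each $\kappa$:
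$$F_2=\tfrac12(\eta,\eta),\qquad V^0=V-\sum_{\alpha>0,\ \alpha^\vee(\kappa)=1}\frac{\ell_\alpha}{\alpha^\vee(\eta)^2}.$$

**Proposition 3.3.1.** *The operators*
$$f=\mathrm{Tr}(F_2),\qquad h=[\Theta,f],\qquad e=\Theta-\hbar\,\mathrm{Tr}(uV^0)$$
*form an $\mathfrak{sl}_2$-triple commuting with $\pi_{\rm st}$. If $F\in\widehat R$ is homogeneous of degree $j$ in $\eta$, then $\mathrm{Tr}(cF)$ commutes with $f$ and has $h$-weight $-j$.*

*Proof.* Let $\mathsf E$ be the Euler vector field in $\eta$. By (7),
$$[h,\mathrm{Tr}(cF)]=-\mathrm{Tr}(c\,\mathsf EF).\tag{8}$$
Together with commutativity, this gives the last assertion, and the relations $[h,f]=-2f$ and $[e,f]=h$.

By (5) and (6), we have $[\Theta,F_2]=K(\mathsf E+r/2)$. Hence
$$[\Theta,[\Theta,F_2]]=\tfrac12[\Omega,\mathsf E]=\Omega+u(u-K)\,(2+\mathsf E)V .$$
The operator $2+\mathsf E$ kills the polar part of $V$, so we may replace $V$ by $V^0$. Put $v=\hbar\,\mathrm{Tr}(uV^0)$. Taking traces and using (8), we get
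$$[\Theta,h]=-2\Theta+2v-[h,v].$$
This says that $[h,e]=2e$.

Finally, $\pi_{\rm st}$ has weight zero and commutes with $f$, so it also commutes with $e$. ∎

## 4 Quantum multiplication

In this section we prove Theorem 1.2.3, as an identity of cycles.

### 4.1 Statement

**4.1.1. Reduced classes.** For $d>0$, the symplectic form gives a surjective cosection of weight $\hbar$ on the obstruction sheaf of $\overline M_d$. Present the obstruction theory by vector bundles $\mathcal V_0\to\mathcal V_1$. The virtual cone $\mathfrak C\subset\mathcal V_1$ is supported in the kernel of the cosection [KiL]. Intersecting it with the zero section of this kernel gives a class $[\overline M_d]^{\rm red}$ of dimension $\dim M$, and
$$[\overline M_d]^{\rm vir}=\hbar\,[\overline M_d]^{\rm red}.$$
We use three properties of the non-equivariant reduced class.

1. It is a homogeneous component of $c(\mathcal V_1)\cap s(\mathfrak C)$. So it does not depend on the cosection, and it is preserved by analytic isomorphisms of obstruction theories.
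2. It vanishes if the obstruction sheaf surjects onto $\mathcal O^{\oplus2}$.
3. It commutes with Gysin pullback, for compatible obstruction theories and cosections. Indeed, up to sign it is the localized virtual class of $\overline M_d\times\mathbb A^1$, with the cosection multiplied by the coordinate. Localized classes have this property by [CKL].

**4.1.2.** For a root $\alpha$, the tautological section $\alpha(\varphi)$ on $\widetilde C$ has equivariant class $u$, and it vanishes only over $\mathfrak d$. Let $W_\alpha$ be the stabilizer of $\alpha$. Define $Y_{\alpha,k}$ to be the pushforward to $\mathcal H(\mathfrak d)$ of
$$|W_\alpha|^{-1}\operatorname{div}\alpha(\varphi)\cap\bigl([Z_{k\alpha^\vee}]-[Z_0]\bigr).$$
This cycle has dimension $\dim M$, and it acts on $H$ as $\mathrm{Tr}\bigl(u\sum_{\beta\in W\alpha}(X^{k\beta^\vee}-1)\bigr)$.

**Theorem 4.1.3.** *As cycles on $\mathcal H(\mathfrak d)$,*
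$$\sum_{d>0}d\,q^d\,\mathrm{ev}_*[\overline M_d]^{\rm red}=\sum_{\alpha\in\Phi/W}\ \sum_{k\ge1}\frac{k\ell_\alpha\, q^{k\ell_\alpha}}{1-q^{k\ell_\alpha}}\,Y_{\alpha,k}.\tag{9}$$

By (2), both sides are top-dimensional, so the identity also holds equivariantly. Together with (1), it implies Theorem 1.2.3.

### 4.2 Proof

**4.2.1. Adding two poles.** The identity is étale local on $A$. Fix $a_0\in A$, and let $D$ consist of two points outside $\mathfrak d_{a_0}$. Then $M\subset M_L$ is the transverse zero locus of the two residues.

On an étale neighbourhood of $a_0$ in $A_L$, the discriminant splits as $\mathfrak d'\sqcup\mathfrak d''$. Here $\mathfrak d''$ specializes to a multiple of $D$. The part $\mathfrak d'$ avoids $D$, and restricts over $A$ to the original discriminant.

Let $\overline M{}'_d$ be the stack of stable maps to $M_L$ for which the isomorphism of Lemma 2.3.2 extends across $\mathfrak d''$. This condition is open and closed, because it says that the induced map to the affine Grassmannian at $\mathfrak d''$ has degree zero. Along such a curve, the fibres of the bundle at $D$ and the residues are constant.

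These curves therefore lift to the stack of Higgs bundles framed at $D$, without changing the obstruction sheaf. That stack is symplectic, with Hamiltonian reduction $M$. So $\overline M{}'_d$ has a surjective cosection extending that of $\overline M_d$. By §4.1.1(3), the Gysin pullback of $[\overline M{}'_d]^{\rm red}$ to $M$ is $[\overline M_d]^{\rm red}$.

Define $Y'_{\alpha,k}$ on $\mathcal H(\mathfrak d')$ as in §4.1.2, using only moving points outside $\mathfrak d''$. By §2.3.1, the Gysin pullback of $[Z_\lambda]$ from $M_L$ to $M$ is $[Z_\lambda]$. Hence $Y'_{\alpha,k}$ pulls back to $Y_{\alpha,k}$. It now suffices to prove (9) for $\overline M{}'_d$ and $Y'_{\alpha,k}$.

**4.2.2. Reduction to nodal curves.** Consider a component of $\mathcal H(\mathfrak d')$ of dimension $\dim M_L$, with image $S$ in the base. For dimension reasons, equality holds for $S$ in Lemma 2.2.1, all of $\delta$ comes from $\mathfrak d'$, and the component dominates a component of $\chi^{-1}(S)$.

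Its general point therefore lies over a regular Higgs bundle $m$, for which $a=\chi(m)$ is nodal with all its nodes in $\mathfrak d'$. Choose an analytic section of $\chi$ through $m$. Restrict it to a polydisc $\mathbb D$ transverse to $S$, whose coordinates are the smoothing parameters $b_1,\dots,b_\delta$.

Since $m$ is general, the coefficient of our component can be read off after pulling back to $\mathbb D$. It is the coefficient of a $\delta$-dimensional component of the fibre over $m$.

**4.2.3. The local model.** Consider one node, with root $\alpha$ and root homomorphism $\iota\colon\mathrm{SL}_2\to G$. For $v=(v_1,v_2)$ with $v_1v_2=b$, put
$$\phi_v=\begin{pmatrix}t&-v_1\\v_2&-t\end{pmatrix}.$$
Regular elements with the same characteristic polynomial are locally conjugate. So, on a disc around the node and in suitable trivializations, the Higgs field of our section is $\varphi_0+\iota(\phi_{(b,1)})$, where $\varphi_0$ takes values in $\ker\alpha\subset\mathfrak t$.

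Near the boundary of the disc, let $y=\sqrt{t^2-b}$ be the branch close to $t$, and put $\zeta=t+y$. The matrix
$$g_v=\frac1{\sqrt{2y\zeta}}\begin{pmatrix}\zeta&v_1\\v_2&\zeta\end{pmatrix}\in \mathrm{SL}_2$$
satisfies $\phi_vg_v=g_v\operatorname{diag}(y,-y)$. We call it a *framing*. For $v'=(v_2^{-1},v_1v_2^2)$, one checks that
$$\begin{pmatrix}0&v_2^{-1}\\-v_2&2t\end{pmatrix}g_v=g_{v'}\operatorname{diag}(\zeta^{-1},\zeta).\tag{10}$$

For each $k\in\mathbb Z$, take a copy of the $v$-plane with $|b|$ small, and give it the framing $g_v\operatorname{diag}(\zeta^{-k},\zeta^{k})$. Glue consecutive copies by $v\mapsto v'$. By (10), we get a family of framed Higgs bundles over a surface $\mathcal T$, the infinite type A resolution. Multiplying the framing by a constant matrix $\operatorname{diag}(c,c^{-1})$ replaces $v$ by $(c^{-2}v_1,c^2v_2)$.

The fibre $\mathcal T_0=\{b=0\}$ is a chain of $(-2)$-curves $E_i$, $i\in\mathbb Z$, numbered so that $E_0$ contains the base point $v=(0,1)$. For $b=0$ the framings are meromorphic in $t$. They identify $\mathcal T_0$ with the connected component of the affine Springer fibre through $m$. Each $E_i$ is a line in the affine Grassmannian of $\mathrm{SL}_2$. So its $\Theta$-degree is the Dynkin index of $\iota$, which is $\ell_\alpha$ [KNR].

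Regluing our section at all the nodes gives a map from $\mathcal T^\delta\times(\text{polydisc})$ to $M_L$. The $\delta$ directions in $\operatorname{Lie}P_a$ given by constant regluings are independent. Indeed, $\mathrm H^0(C\smallsetminus\mathfrak d_a,J_a)$ is countable by anisotropy, so $\mathcal T_0^\delta\to M_L$ has countable fibres.

Now also translate by the exponentials of small vectors in a complement to these directions. We obtain a map of smooth spaces of equal dimension,
$$\mathcal T^\delta\times(\text{polydisc})\longrightarrow M_L.\tag{11}$$
It is étale wherever the Higgs field is regular, because the regular locus is a $P$-torsor. The remaining points have codimension two, so (11) is étale everywhere.

**4.2.4. The left side of (9).** By Lemma 2.3.2, the fibre of $\overline M{}'_d$ over $m$ consists of the stable maps to $\mathcal T_0^\delta$ through the base point. Since (11) is étale, §4.1.1(1) lets us compute on $\mathcal T^\delta$.

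If $\delta=0$, there are no curves. Suppose that $\delta\ge2$. Curves moving in only one factor cannot sweep out a $\delta$-dimensional component. For curves moving in two or more factors, the symplectic forms of the factors give two independent cosections, so the reduced class vanishes. In both cases the coefficient is zero.

Let $\delta=1$. By Maulik's theorem [Mau, Theorem 1.1], the reduced class on $\mathcal T$ vanishes in two-point invariants unless the curve class is $jE$, with $E$ a connected reduced chain. In that case the invariant with divisor insertions $D_1,D_2$ is $j^{-1}(D_1\cdot E)(D_2\cdot E)$. So the evaluation cycle is $j^{-1}[E\times E]$.

The slice $\mathbb D$ meets $E_0$ transversally, and meets no other $E_i$. The number of chains of length $k$ containing both $E_0$ and $E_i$ is $\max(k-|i|,0)$. Since $d=jk\ell_\alpha$, the coefficient of $E_i$ is
$$\sum_{k>|i|}\ \sum_{j\ge1}k\ell_\alpha\,q^{jk\ell_\alpha}\,(k-|i|).\tag{12}$$

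**4.2.5. The right side of (9).** The cycle $Y'_{\alpha,k}$ modifies a Higgs bundle at only one point. So its coefficient is zero when $\delta\ge2$.

Let $\delta=0$. Near a zero of $\alpha(\varphi)$, the modification by $k\alpha^\vee$ stays in the affine Grassmannian of $\iota(\mathrm{SL}_2)$. The affine Springer fibre of $\mathrm{SL}_2$ at a simple branch point is a single point. So the limiting modification is trivial, and the contributions of $Z_{k\alpha^\vee}$ and $Z_0$ cancel.

Let $\delta=1$. Only the Weyl orbit of the root $\alpha$ of the node contributes. Above the node there are $|W_\alpha|$ points of $C_a$ at which $\alpha(\varphi)$ vanishes. They contribute equally, and this cancels the factor $|W_\alpha|^{-1}$.

Near one of them, $\widetilde C|_{\mathbb D}$ has coordinates $(\zeta_1,\zeta_2)$, the values of $t+y$ and $t-y$ at the moving point. Thus
$$b=\zeta_1\zeta_2,\qquad\alpha(\varphi)=\zeta_1-\zeta_2 .$$
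On the curve $y^2=t^2-b$, the function
$$\Bigl(\frac{\zeta_2}{\zeta_1}\Bigr)^{1/2}\cdot\frac{\zeta-\zeta_1}{\zeta-\zeta_2}$$
has norm one. Its divisor is the moving point minus its conjugate. So modification by $k\alpha^\vee$ multiplies the framing by the $\pm k$-th power of this function.

The first factor moves the base point of $\mathcal T$ to $v_2=(\zeta_2/\zeta_1)^{\pm k}$. On the boundary of the disc, the second factor is holomorphic in $(\zeta_1,\zeta_2)$ and equals $1$ at the origin. It therefore does not affect limits at the origin. Hence it suffices to resolve the toric map
$$(\zeta_1,\zeta_2)\longmapsto(b,v_2)=\bigl(\zeta_1\zeta_2,\ (\zeta_2/\zeta_1)^{\pm k}\bigr).$$

This map is resolved by inserting the rays through $(k+i,k-i)$ for $|i|<k$. Let $d_i=\gcd(k+i,k-i)$. The $i$-th exceptional curve maps onto $E_{\pm i}$ with degree $d_i$, and $\zeta_1-\zeta_2$ vanishes along it to order $(k-|i|)/d_i$.

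So the coefficient of $E_i$ in $Y'_{\alpha,k}$ is $\max(k-|i|,0)$. This agrees with (12), and proves Theorem 4.1.3. ∎

## 5 Modularity and S-duality

### 5.1 Proof of Theorem 1.2.4

Let $U(\tau)\in\widehat R$ be obtained from $\sum_{\alpha>0}\ell_\alpha\wp(\alpha^\vee;\ell_\alpha\tau)$ by removing the same polar part as for $V^0$. Since $\mathrm{Tr}(u)=2g-2$, Theorem 1.2.3 and Proposition 3.3.1 give
$$\Theta\star{}+c_G\hbar=e+\hbar\,\mathrm{Tr}\bigl(u\,U(\tau)\bigr).$$
The action of $\widehat R$ factors through a finite jet, so the series converges for $|q|<1$.

Let $U_j$ be the part of $U$ of degree $j$ in $\eta$, and put $\Psi_j=\hbar\,\mathrm{Tr}(uU_j)$. The commutation relations follow from Proposition 3.3.1.

At an $N_0$-torsion point, the $j$-th Taylor coefficient of $\wp$, with the pole removed, is a modular form of weight $j+2$ for $\Gamma(N_0)$. So we may take $N=nN_0$. At $\kappa=1$, write $\wp(t;\tau)=t^{-2}+\sum_j\wp_j(\tau)t^j$, where each $\wp_j$ has level one. Then
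$$U_j(\tau)=\sum_{\alpha>0}\ell_\alpha\,\wp_j(\ell_\alpha\tau)\,(\alpha^\vee)^j,\tag{13}$$
which is modular for $\Gamma_0(n)$.

For $J=J(\gamma,\tau)$, a computation with $2\times2$ matrices gives
$$\frac z{2\pi i}\,\frac{dJ}{d\tau}J^{-1}+(c\tau+d)^{-2}JeJ^{-1}=e .$$
Also $J\Psi_jJ^{-1}=(c\tau+d)^{-j}\Psi_j$, since $\Psi_j$ has weight $-j$ and commutes with $f$. Hence, for any $\gamma\in\mathrm{SL}_2(\mathbb R)$ and any flat $s$, the function $\tilde s(\tau)=J(\gamma,\tau)s(\gamma\tau)$ satisfies
$$z\,q\frac{d\tilde s}{dq}=\Bigl(e+\sum_j\Psi_j|_{j+2}\gamma\Bigr)\tilde s.\tag{14}$$
This proves the theorem. ∎

### 5.2 The isogeny correspondence

**5.2.1.** We have $\mathfrak t'=\mathfrak t^*$, and the coroots of $G'$ are $\alpha'^\vee=\alpha$, with $\ell'_\alpha=n/\ell_\alpha$. The invariant form defines a $W$-equivariant isomorphism
$$\psi\colon\mathfrak t\to\mathfrak t',\qquad\psi(\alpha^\vee)=\ell_\alpha\,\alpha'^\vee .$$
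It maps $Q^\vee$ into $Q'^\vee$, and $\psi/\sqrt n$ is an isometry.

The map $\psi$ identifies $A$ with $A'$, preserving the cameral curves and $\delta$. By §2.1, it induces a homomorphism $\psi\colon P\to P'$ with $\psi(p_\lambda)=p_{\psi\lambda}$. This is an isogeny on the smooth fibres.

Use Kostant sections to embed $P$ in $M$ and $P'$ in $M'$. Let $\Gamma\subset M\times_AM'$ be the closure of the graph of $\psi$. It is stable under $P$ and under $\mathbb G_m$, and it defines a map $\Gamma\colon H\to H'$.

**Lemma 5.2.2.** *For $F\in R$, we have $\Gamma\circ\mathrm{Tr}(cF)=\mathrm{Tr}(c\,\psi_*F)\circ\Gamma$.*

*Proof.* Off the discriminant, a Higgs bundle $m$ is the same as a $J$-torsor $m^\circ$. Let $\Xi$ be the set of pairs $(m,m')$ with $m'^\circ\cong\psi(m^\circ)$.

We claim that $\Gamma\subset\Xi$. A point of $\Gamma$ is the limit of points of the graph along a trait. Over the trait we have two $J'$-torsors on the complement of the discriminant, and an isomorphism between them on the generic fibre. Its order along the special fibre is a monodromy-invariant cocharacter, hence zero. So the isomorphism extends, which proves the claim.

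For fixed $m$, any two bundles $m'$ with $(m,m')\in\Xi$ are isomorphic off the discriminant. By Lemma 2.2.1, every substack contained in $\Xi$ therefore has dimension at most $\dim M$.

The composites $\Gamma\circ[F]$ and $[\psi_*F]\circ\Gamma$ are classes of dimension $\dim M+1$ in $M\times_AM'\times C$. Over the unramified locus they are equal as cycles, since $\Gamma$ is $P$-stable. Over $\mathfrak d$, their supports map quasi-finitely into $\Xi$, so these parts have dimension at most $\dim M$. Hence the two classes are equal. ∎

**Lemma 5.2.3.** *The map $\Gamma_{\rm st}=\pi'_{\rm st}\circ\Gamma\colon H_{\rm st}\to H'_{\rm st}$ is an isomorphism.*

*Proof.* We use Ngô's support theorem [Ngô, §§7.2, 7.8]. It applies when the total space is smooth and the locus $\{\delta\geq k\}$ has codimension at least $k$ for all $k$. It states that every simple perverse constituent of the stable part of $\mathrm R\chi_*\mathbb C$ has full support. Its hypotheses hold for $M$ and $M'$ by §2.1 and Lemma 2.2.1.

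The map $\Gamma_{\rm st}$ comes from a morphism between the two stable parts. Over a dense open subset of $A$, this morphism is induced by an isogeny, so it is invertible there. By full support, it is invertible on all perverse cohomology sheaves. ∎

### 5.3 Proof of Theorem 1.2.5

Since $\psi_*F_2=nF_2'$, Lemma 5.2.2 gives $\Gamma_{\rm st}f=nf'\Gamma_{\rm st}$. So $\Gamma_{\rm st}$ identifies the weight filtrations of the nilpotent operators $f$ and $f'$. These filtrations are split by $h$ and $h'$.

It follows that the weight zero component $\Gamma_0$ of $\Gamma_{\rm st}$ is invertible. It still satisfies Lemma 5.2.2 for homogeneous germs $F$, because then $\mathrm{Tr}(cF)$ is homogeneous for $h$.

Put $\mathcal S=n^{h'/2}\,\Gamma_0$. Then
$$\mathcal S\,\mathrm{Tr}(cF)\,\mathcal S^{-1}=\mathrm{Tr}\bigl(c\,(\psi/\sqrt n)_*F\bigr).$$
In particular, $\mathcal S$ intertwines $f$ with $f'$ and $h$ with $h'$. It therefore intertwines $e$ with $e'$.

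It remains to compare the forms (13). Write $\ell=\ell_\alpha$ and $\ell'=n/\ell$. We have
$$\wp_j(\ell\tau)|_{j+2}w_n=\Bigl(\frac{\ell'}{\sqrt n}\Bigr)^{j+2}\wp_j(\ell'\tau),\qquad\Bigl(\frac\psi{\sqrt n}\Bigr)_*(\alpha^\vee)^j=\Bigl(\frac\ell{\sqrt n}\Bigr)^j(\alpha'^\vee)^j .$$
Since $\ell\cdot(\ell'/\sqrt n)^{j+2}(\ell/\sqrt n)^j=\ell'$, we obtain
$$\mathcal S\,(\Psi_j|_{j+2}w_n)\,\mathcal S^{-1}=\Psi_j'$$
on the stable parts. Equation (14) with $\gamma=w_n$ completes the proof. ∎

## 6 Application: the quantum square of the theta divisor

We finish with an explicit computation, which also shows that the quantum corrections are non-zero.

**Corollary 6.1.** *Let $\sigma_3(d)=\sum_{k\mid d}k^3$. Then*
$$\Theta\star\Theta=\Theta^2+\frac{4(g-1)(r+2|\Phi|)}{r}\,\hbar^2\sum_{\alpha>0}\ell_\alpha^2\sum_{d\ge1}\sigma_3(d)\,q^{d\ell_\alpha}.$$

*Proof.* Let $F\in R$ vanish at $1$, and write its quadratic part there as $\beta F_2$. Then $F\cdot1=0$, so
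$$\mathrm{Tr}(uF)\Theta=-\mathrm{Tr}(u[\Theta,F])\,1 .$$
Let $\xi_j$ be an orthonormal basis of $\mathfrak t^*$. By (4) and (6), the element $[\Theta,F]$ is the symmetrization of
$$-\sum_j\xi_j\cdot(\partial_{\xi_j}F)-\frac12\Bigl(K\Delta F+u\sum_{\alpha>0}\coth(\alpha^\vee/2)\,\partial_{(\alpha^\vee,-)}F\Bigr).$$
Each $X^\lambda$ fixes the class $1$, and $dF$ vanishes at $1\in T^\vee$. Hence $[\Theta,F]\cdot1=-\frac\beta2(rK+|\Phi|u)$. Integrating over $C$ gives
$$\mathrm{Tr}(uF)\Theta=\beta\,(g-1)(r+2|\Phi|)\,\hbar .$$

Apply this to the function in Theorem 1.2.3. The quadratic part of $X^{k\alpha^\vee}+X^{-k\alpha^\vee}-2$ is $k^2(\alpha^\vee)^2$. Its average over $W$ is $(4k^2\ell_\alpha/r)F_2$, and the formula follows. ∎

The class $\hbar^2$ is non-zero in $H$ whenever the complement of $A$ has codimension at least three, for example when $G=\mathrm{SL}_2$ and $g\geq3$.

For $\mathrm{SL}_2$ the coefficient of $\hbar^2q$ is $20(g-1)$, and this can be checked directly. Curves of degree one sweep out the fibres over the quadratic differentials with a double zero. These differentials form the dual variety of the bicanonical curve, which has degree $10(g-1)$ in variables of weight $2\hbar$.
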